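# The critical contact process on ℤ with strong disorder: exact exponents and the law of its rightmost point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest neighbour contact process on $\mathbb Z$ with i.i.d. random rates. For strong disorder, we prove that the critical process survives up to time $t$ with probability $(\log t)^{-\beta+o(1)}$, where $\beta=(3-\sqrt5)/2$. Its rightmost point, divided by $(\log t)^2$, converges to the limit law of Sinai's walk. For the model with good and bad sites, we also prove that $\beta$ is the exponent with which the survival probability vanishes at the critical point.

## 1. Introduction and main results

### 1.1. Background

Much of what is known about the contact process on $\mathbb Z$, and about planar oriented percolation, comes from the study of the rightmost infected point [8]. Seen from that point, the process converges in distribution in all three phases. This is due to Galves and Presutti [10] above the critical point, to Cox, Durrett and Schinazi [6] at it, and to Andjel [2] below it (see [3] for continuous time). At criticality, Duminil-Copin, Tassion and Teixeira [7] obtained polynomial bounds for the position of this point and for the survival probability. The limit law and the critical exponents remain unknown.

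We consider these questions when the rates are random in space. Bramson, Durrett and Schonmann [4] showed that the process can then survive while its rightmost point has zero speed. Sufficient conditions for survival or extinction were given by Liggett [14], Andjel [1], Klein [13], and Newman and Volchan [17]. These conditions do not reach the critical point.

Hooyberghs, Iglói and Vanderzande [11] applied the decimation method of Ma, Dasgupta and Hu [15] to this model. They predicted that, for strong disorder, it has the "infinite randomness" exponents found by Fisher [9] for the quantum Ising chain. Simulations agree with this [19]. The decimation rules are only approximate, however. Over a length $L$ their errors add up to order $L$, while the effect to be computed has order $\sqrt L$.

Here we prove the predicted exponents and identify the limit law of the rightmost point. To our knowledge, no critical exponent of this model had been determined rigorously.

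### 1.2. Definitions

Let $H\ge1$, and let $(\delta_x,\lambda_x)$, $x\in\mathbb Z$, be i.i.d. with law $Q$ on $[e^{-H},1]^2$. Any rates bounded away from $0$ and $\infty$ take this form after a change of time unit.

Place death marks at rate $\delta_x$ on each site $x$. Place arrows at rate $\lambda_x$ in each direction on each bond $(x,x+1)$. A *path* moves forward in time, may follow arrows, and meets no death mark. Let $\xi^A_t$ be the set of sites reached at time $t$ by paths from $A\times\{0\}$, and put
$$r_t=\sup\xi_t^{(-\infty,0]}.$$

The probability $P$ averages over both rates and marks. Probabilities given the rates are called *quenched*. The process *survives* if $\theta=P(\xi^0_t\ne\emptyset\text{ for all }t)>0$. Throughout,
$$\beta=\frac{3-\sqrt5}{2}.$$
The letters $c,C$ denote universal positive constants, and $C_q$ depends only on $q$.

### 1.3. Theorems

**Theorem 1.1.** *There are numbers $\gamma\in\mathbb R$ and $\sigma\ge0$, depending continuously on $Q$ for fixed $H$, such that*
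$$\bigl|\gamma-E\log(\lambda_0/\delta_0)\bigr|+\Bigl|\sigma-\sqrt{\operatorname{Var}\log(\lambda_0/\delta_0)}\Bigr|\le CH^{0.95}.\tag{1.1}$$
*The process survives if $\gamma>0$ and dies out if $\gamma<0$.*

These numbers are constructed in Lemma 2.1. By continuity, $\gamma=0$ at every critical point. By (1.1), $\sigma>0$ when the disorder is strong.

For example, let $\delta_x=e^{\kappa\omega_x}$ with $\omega_x$ i.i.d., bounded and nonconstant, and let every $\lambda_x$ equal the critical infection rate. The next theorem then applies for all large $\kappa$.

**Theorem 1.2.** *Suppose $\gamma=0$ and $\sigma>0$.*

(a) *As $t\to\infty$, $P(\xi_t^0\neq\emptyset)=(\log t)^{-\beta+o(1)}$. In particular, the process dies out.*

(b) *The variable $\sigma^2r_t/(\log t)^2$ converges in distribution to the limit law of Sinai's walk* [12, 18], *whose density is*
$$\frac2\pi\sum_{j\ge0}\frac{(-1)^j}{2j+1}\exp\Bigl(-\frac{(2j+1)^2\pi^2}{8}|x|\Bigr).$$

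(c) *Let $\tau_L$ be the extinction time of the process on $[0,L]$, started with all sites infected. Then $\log\tau_L/(\sigma\sqrt L)$ converges in distribution to $\max_{[0,1]}|W|$, where $W$ is a standard Brownian motion.*

Our last theorem concerns the model of [4].

**Theorem 1.3.** *Let $\lambda_x=1$. Let $\delta_x$ equal $e^{-\kappa}$ with probability $\rho$, and $e^{\kappa}$ otherwise. For every sufficiently large $\kappa$ there is $\rho_c\in(1/4,3/4)$ such that the process survives if and only if $\rho>\rho_c$. Theorem 1.2 applies at $\rho_c$, and*
$$\theta(\rho)=(\rho-\rho_c)^{\beta+o(1)}\qquad\text{as }\rho\downarrow\rho_c .$$

We do not know whether $\sigma>0$ at criticality for arbitrarily weak disorder.

In Section 2 we state three lemmas and derive the theorems from them. Section 3 contains the proofs of the lemmas.

## 2. Proofs of Theorems 1.1, 1.2 and 1.3

List the sites and bonds of $\mathbb Z$ in their natural alternating order. A *segment* is a finite set of consecutive elements of this list. An *interval* $[a,b]$ is a segment which begins and ends with a site. A *traversal* of a segment is a path which crosses all its bonds, from one end to the other.

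For fixed rates, define:

- $d_I(t)$, the probability that no path stays in the segment $I$ throughout $[0,t]$;
- $h_I(t)$, the probability that $I$ is traversed from left to right during $[0,t]$.

By time reversal, traversals from right to left have the same probability. Let $\tau(I)$ and $T(I)$ be the times at which $d_I$ and $h_I$ reach $1-1/e$. We set $\tau(I)=1$ if $I$ has no site, and $T(I)=1$ if it has no bond. Put
$$M(I)=\log\tau(I),\qquad B(I)=\log T(I).$$

Both are nonnegative and increase with $I$. Prescribing marks element by element gives a universal $C_1\ge10$ such that $M,B\le C_1HL/2$ on any interval with $L$ sites.

The functions $1-d_I$ and $1-h_I$ are submultiplicative. Hence, if $(f,t_0)$ is $(d_I,\tau(I))$ or $(h_I,T(I))$, and $1\le u\le t$, then
$$1-f(t)\le e^{-\lfloor t/t_0\rfloor},\qquad f(t)\le 2t/t_0,\qquad f(t)\ge\tfrac14\min\{1,tf(u)/u\}.\tag{2.1}$$

For a function $S$ on the sites, let
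$$\operatorname{rise}_S(I)=\max_{x\le y\text{ in }I}\bigl(S(y)-S(x)\bigr),\qquad \operatorname{drop}_S(I)=\operatorname{rise}_{-S}(I).$$

Let $\Lambda$ be an interval with $L$ sites. An *extension* $\hat J$ of an interval $J\subset\Lambda$ is obtained by attaching a new bond at neither, one or both of its ends. A new bond has rate $e^{-w}$ for some $w\in[0,C_1HL]$. We extend $S$ so that it decreases by $w$, from left to right, across that bond.

For $E\ge1$, we call $S$ an *$E$-potential for $\Lambda$* if, for all such $J$ and $\hat J$,
$$|M(J)-\operatorname{rise}_S(J)|\le E,\qquad |B(\hat J)-\operatorname{drop}_S(\hat J)|\le E.\tag{2.2}$$

The main step is to show that a Brownian motion is a potential, with an error much smaller than $\sqrt L$. The infection then lives on the rises of the Brownian path and is stopped by its drops. It survives as long as, at each scale, the rise around the origin exceeds the next drop to be crossed. The probability of this event gives $\beta$.

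**Lemma 2.1.** *There are $\gamma$ and $\sigma$, continuous in $Q$ and satisfying (1.1), with the following properties.*

(a) *The rates can be coupled with a two-sided standard Brownian motion $W$ so that $V(x)=\gamma x+\sigma W(x)$ is an $E_L$-potential for $[-L,L]$ for every $L$. Here $\|E_L\|_q\le C_qHL^{0.499}$ for all $q<\infty$.*

(b) *In the model of Theorem 1.3, $\gamma$ is continuously differentiable in $\rho\in[1/4,3/4]$, and $|\gamma'(\rho)-2\kappa|\le C\kappa^{0.95}$.*

We enlarge $E_L$ so that it also bounds the oscillation of $V$ on unit subintervals of $[-L,L]$. This allows us to ignore the rounding of real endpoints to integers.

Suppose $\sigma>0$. For $g>0$, let $p_g<0<q_g$ be the points closest to $0$ for which the drop of $\sigma W$ on $[p_g,0]$, respectively on $[0,q_g]$, equals $g$. Put
$$U_g=\max_{[0,q_g]}\sigma W,\qquad U'_g=-\min_{[p_g,0]}\sigma W.$$

**Lemma 2.2.** *For every $\alpha>0$ there is $\eta_0>0$ such that, if $|z-1|\le\eta_0$ and $s$ is large, then for all $g_0>0$*
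$$e^{-(\beta+\alpha)s}\le P\bigl(U_g+U'_g\ge zg\text{ for all }g\in[g_0,g_0e^s]\bigr)\le e^{-(\beta-\alpha)s}.$$

For $z=1$ this Brownian exponent is due to Fisher [9], and it was established by Cheliotis [5] in his work on Sinai's diffusion. We include a proof because we need $z\ne1$.

**Lemma 2.3.** *Fix the rates.*

(a) *Let $S$ be an $E$-potential for an interval containing $[p,q]$, and let $z\in[p,q]$. The probability that a path from $(z,0)$ reaches $q$ within $[p,q]$ is at most*
$$\exp\Bigl(\min_{[p,q]}S-\min_{[p,z]}S+CE\Bigr).$$
*For reaching $p$, the bound is $\exp(\max_{[z,q]}S-\max_{[p,q]}S+CE)$.*

(b) *Let $I_0\subset I_1\subset\cdots$ be intervals and let $1\le m_0\le m_1\le\cdots$. Suppose that $M(I_j)\ge B(I_{j+1})+2m_j$ for $j<n$. Outside an event of probability at most $C\sum_{j<n}(j+1)e^{-m_j}$, the following hold. If $n<\infty$, the processes in $I_n$ started from $I_0$ and from $I_n$ agree after time $ne^{m_{n-1}}T(I_n)$. If $n=\infty$, the process started from $I_0$ never dies.*

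**Proof of Theorem 1.1.** Almost surely, $E_L$ and $\max_{[-L,L]}|W|$ are $o(L^{0.6})$.

If $\gamma<0$, Lemma 2.3(a) shows that the quenched probability of reaching $\pm L$ from the origin tends to $0$. An infection confined to a finite interval dies out.

If $\gamma>0$, then for large $L$
$$M([-L,L])\ge\gamma L,\qquad B([-2L,2L])\le L^{2/3}.$$
Apply Lemma 2.3(b) with $I_j=[-2^jL,2^jL]$ and $m_j=(2^jL)^{1/2}$. ∎

**Proof of Theorem 1.2(a).** Let $\Gamma=\log t$. Fix small $a,\eta>0$ and put $a'=a/1000$. Outside an event whose probability decays faster than any power of $\Gamma$, we have, for all $g,L\ge\Gamma^a$,
$$q_g-p_g\le g^{2+a'},\qquad E_L\le L^{0.4995},\qquad \max_{[-L,L]}|\sigma W|\le L^{1/2+a'}.\tag{2.3}$$
Assume (2.3). The error in (2.2) on $[p_g,q_g]$ is then $o(g)$.

*Upper bound.* Suppose that $U_g+U'_g<(1-\eta)g$ for some $g\in[\Gamma^a,\Gamma/3]$. We have $V(q_g)=U_g-g$ and $V(p_g)=g-U'_g$. By Lemma 2.3(a), the infection from $0$ reaches $\{p_g,q_g\}$ with quenched probability at most $2e^{-\eta g/2}$.

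Moreover, $|V|\le g$ on $[p_g,q_g]$, so $\tau([p_g,q_g])\le t^{0.7}$. By (2.1), the quenched probability of survival up to time $t$ decays faster than any power of $\Gamma$. Lemma 2.2 now gives
$$P(\xi^0_t\ne\emptyset)\le\Gamma^{-(1-a)(\beta-\alpha)+o(1)}.$$

*Lower bound.* Suppose that
$$U_g+U_g'\ge(1+\eta)g\qquad\text{for all }g\in[\Gamma^a,2\Gamma].\tag{2.4}$$
Let $g_j=\Gamma^{2a}(1+\eta/2)^j$, let $n$ be the first index with $g_n\ge\Gamma$, and put $I_j=[p_{g_j},q_{g_j}]$. The rise on $I_j$ is at least $(1+\eta)g_j$.

We claim that the drop on $I_j$ is at most $g_j+\Gamma^a$. Only pairs $x<0<y$ need to be checked. Let $g'$ and $g''$ be the drops on $[x,0]$ and $[0,y]$. Both are at most $g_j$, and
$$V(x)\le g'-U'_{g'},\qquad -V(y)\le g''-U_{g''}.$$
With $g=\min(g',g'')$, it follows from (2.4) that
$$V(x)-V(y)\le g_j+g-U_g-U'_g\le g_j+\Gamma^a.$$

Thus Lemma 2.3(b) applies with $m_j=\eta g_j/5$. Also $\tau(I_n)\ge t^{1+\eta/2}$. Hence the infection from $I_0$ is alive at time $t$ with quenched probability at least $1/2$.

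Since $I_0\subset[-\Gamma^{5a},\Gamma^{5a}]$, translation invariance and a union bound give
$$3\Gamma^{5a}P(\xi_t^0\ne\emptyset)\ge\Gamma^{-\beta-\alpha+o(1)}.$$
Let $a$, $\alpha$ and $\eta$ tend to $0$. ∎

**Proof of Theorem 1.2(b) and (c).** Let $\Gamma=\log t$. Measure space in units of $\Gamma^2/\sigma^2$ and $V$ in units of $\Gamma$. Then $V$ is a standard Brownian motion, and on bounded sets the error in (2.2) tends to $0$ in probability.

A *1-minimum* is the minimum point of $V$ on an interval whose two endpoints are at least $1$ higher. A *1-maximum* is defined symmetrically. These points form a discrete set and alternate [16].

Let $x^-<0<x^+$ be consecutive 1-minima, and let $x^*$ be the 1-maximum between them. By [12], $x^*$ has the stated density. Almost surely:

- $V(x^*)-V(x^\pm)>1$;
- the drop on $A=[x^-,x^*]$ and the rise on $D=[x^*,x^+]$ are less than $1$;
- on each of $A$ and $D$, the extreme values of $V$ are attained only at the endpoints.

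The law of the rescaled $V$ does not depend on $t$. We may therefore assume that the finitely many strict inequalities used below hold with a fixed margin. Fix a small $\eta>0$. We show that $|r_t-x^*|\le\eta$ with probability tending to $1$.

Consider a path from $(-\infty,0]\times\{0\}$ which reaches $x^+$ by time $t$. Either it traverses $D$, or it starts in $[x^*,0]$ and reaches $x^+$ within $D$. By (2.1) and Lemma 2.3(a), both events have probability bounded by a negative power of $t$. The union bound over starting sites costs only a power of $\log t$.

Suppose there is no such path, and that a site of $[x^*+\eta,x^+]$ is infected at time $t$. Follow its infection backwards. It either stays in $D$ for time $t$, or reaches $x^*$ within $D$. By time reversal, the same two estimates apply. Hence $r_t\le x^*+\eta$ with high probability.

For $z\in(x^-,x^*]$, the rise on $[x^-,z]$ is strictly larger than the drop. By continuity and compactness, finitely many nested intervals lead from $[x^-,\min(0,x^*)]$ to $A$ as in Lemma 2.3(b), with $m_j$ a small multiple of $\Gamma$. Since the drop on $A$ is less than $1$, with high probability $\xi_t^{(-\infty,0]}$ contains the state at time $t$ of the process in $A$ started from $A$.

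In the same way, Lemma 2.3(b) leads from $[x^*-\eta,x^*]$ to $A$. Since the rise on $A$ exceeds $1$, the process in $A$ started from $[x^*-\eta,x^*]$ is alive at time $t$ with high probability. By time reversal, the process in $A$ started from $A$ meets $[x^*-\eta,x^*]$ at time $t$ with high probability. This proves (b).

For (c), return to the original units. By (2.1) and Lemma 2.1, $\log\tau_L/(\sigma\sqrt L)$ converges in distribution to $\operatorname{rise}_W([0,1])$. By Lévy's theorem this has the law of $\max_{[0,1]}|W|$. ∎

**Proof of Theorem 1.3.** After a change of time unit, $H=2\kappa$. By (1.1) and Lemma 2.1(b), for large $\kappa$ the function $\sigma$ is bounded below on $[1/4,3/4]$. Moreover, $\gamma$ has a unique zero $\rho_c$ there, with $\gamma'(\rho_c)>0$. The criterion for survival follows from Theorems 1.1 and 1.2(a) and monotonicity in $\rho$.

It remains to prove that $\theta=\gamma^{\beta+o(1)}$ as $\gamma\downarrow0$. The estimate on the probability of (2.3) is uniform in $\rho$.

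Take $\Gamma=\gamma^{-1+a}$. For $g\le\Gamma$, the drift changes $V$ on $[p_g,q_g]$ by at most $\gamma g^{2+a'}=o(g)$. The proof of the upper bound in Theorem 1.2(a) therefore applies with $t=e^\Gamma$, and gives $\theta\le\Gamma^{-(1-a)(\beta-\alpha)+o(1)}$.

Now take $\Gamma=\gamma^{-1-a}$, and assume (2.3) and (2.4). A positive drift increases rises and decreases drops. So $I_0,\dots,I_n$ still satisfy the hypothesis of Lemma 2.3(b).

Continue the sequence with $I_{n+j}=[-2^jR,2^jR]$ for $j\ge1$, where $R=(2\Gamma)^{2+a'}$. The range of $\sigma W$ on $I_n$ is at least $\Gamma$, so by (2.3) the length of $I_n$ is at least $\Gamma^{2-5a'}$. Therefore, for $j\ge0$,
$$M(I_{n+j})\ge c\,2^j\gamma\Gamma^{2-5a'}\ge c\,2^j\Gamma^{1+a/3},\qquad B(I_{n+j+1})\le C2^j\Gamma^{1+3a'}.$$
Lemma 2.3(b) applies to the infinite sequence, with $m_{n+j}=(2^jR)^{1/2}$. As before, $3\Gamma^{5a}\theta\ge\Gamma^{-\beta-\alpha+o(1)}$. Let $a$, $\alpha$ and $\eta$ tend to $0$. ∎

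## 3. Proofs of Lemmas 2.1, 2.2 and 2.3

Two paths which exchange their order must meet. This gives the following *relay property*. Suppose that two paths in a segment $K$ are both defined during $[s,s']$, and that $K$ is traversed in both directions during $[s,s']$. Then some path in $K$ follows the first one until time $s$ and the second one from time $s'$ on.

### 3.1. Inequalities for fixed rates

In Sections 3.1–3.3, $\Lambda$ is an interval with $L$ sites and arbitrary rates in $[e^{-H},1]$. We put
$$k=C_1HL,\qquad \varepsilon=\log(2HL).$$
The results of Sections 3.1 and 3.2 also hold for extensions, because replacing $H$ by $k$ changes $\varepsilon$ by a bounded factor.

For $u\ge1$, call a site $y$ *$u$-active* if the process in $\Lambda$ started from $y$ is alive at time $u$ with probability at least $1/(3L)$. Every site is $1$-active. Every segment $I$ which contains a site contains a $\tau(I)$-active one.

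**Lemma 3.1.** *The following hold for segments in $\Lambda$.*

(i) *If $u\ge kT(K)$, then $d_K(2u)\ge\frac14\min\{1,u/\tau(K)\}$.*

(ii) *If $I,J\subset K$ are disjoint, then*
$$M(K)+B(K)\ge\max\{M(I)+M(J),\,B(I)+B(J)\}-C\varepsilon.$$

(iii) *If $I$ ends and $J$ begins with the same $u$-active site, then*
$$B(I\cup J)\le\max\{B(I),\,B(J),\,B(I)+B(J)-\log u\}+C\varepsilon.$$
*In particular, $B(I\cup J)\le B(I)+B(J)+C\varepsilon$ for any adjacent segments.*

(iv) *If $J\subset I$ and no site of $I\setminus J$ is $u$-active, then $d_I(t+Lu)\ge\frac12d_J(t)$.*

(v) *If $I,J$ are disjoint and adjacent, and $t\ge1$ is an integer, then $d_{I\cup J}(2t)\ge ct^{-2}d_I(t)d_J(t)$.*

**Proof.** (i) Suppose that for each $0\le j<\lceil\tau(K)/u\rceil$, some path stays in $K$ during $[ju,(j+2)u]$, and $K$ is traversed in both directions during $[(j+1)u,(j+2)u]$. By the relay property, some path stays in $K$ up to time $\tau(K)$. Hence
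$$1-1/e\le\lceil\tau(K)/u\rceil\bigl(d_K(2u)+2e^{-k}\bigr).$$
Since $\tau(K)\le e^{k/2}$, this gives (i).

(ii) Put $u=kT(K)$. If $u\le\tau(K)$, then (i), independence and (2.1) give
$$\frac u{4\tau(K)}\le d_I(2u)d_J(2u)\le\frac{16u^2}{\tau(I)\tau(J)}.$$
This is the bound involving $M(I)+M(J)$. If $u>\tau(K)$, that bound follows from monotonicity.

Now put $u=k\tau(K)$. A traversal of $K$ either stays in $K$ during a whole window $[ju,(j+1)u]$, or takes place within two consecutive windows. Hence
$$1-1/e\le\lceil T(K)/u\rceil\bigl(h_K(2u)+e^{-k}\bigr).$$
Since $h_K\le h_Ih_J$, we conclude in the same way.

(iii) Call the common site $y$. By symmetry we may assume $T(J)\le T(I)$. By decreasing $u$ we may assume $u\le T(J)$.

For $s\le u$, some site is reached from $y$ at time $s/2$ with probability at least $1/(3L^2)$. By time reversal and independence, $(y,0)$ is joined to $(y,s)$ with probability at least $cL^{-4}$.

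Cover $[0,T(J)]$ by windows of length $u$ and translate in time. We find that, with probability at least $u/(4T(J))$, a left-right traversal of $J$ has its first arrow in $[0,u]$ and ends by time $T(J)$. The latest such starting time is a stopping time for the reversed filtration. Given this time, the earlier marks keep their law.

Thus $(y,0)$ is joined to the right end of $J$ by time $T(J)$ with probability at least $cL^{-4}u/T(J)$. Apply the Markov property when $I$ is first traversed. This gives
$$h_{I\cup J}(2T(I))\ge cL^{-4}u/T(J),$$
and (2.1) finishes the proof.

For the last two parts we use an observation. Let $x$ be an extreme site of a segment $K$. Let $\mathcal C$ be the set of space-time points reached within $K$ from time $0$. Suppose that $\mathcal C$ dies by time $t$, and let $s$ be the last time at which it contains $x$.

$(*)$ *A path in $K$ which is defined at time $s$, and which starts at time $0$ or at site $x$, is in $\mathcal C$ from time $s$ on.*

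Indeed, a path starting at $x$ must meet a path of $\mathcal C$ leading to $(x,s-)$. Note also that a path which is in $\mathcal C$ after time $s$ can neither return to $x$ nor last until time $t$.

(iv) Add the sites of $I\setminus J$ one at a time. Suppose that $y$ is added to $K$ next to $x$, and condition on a value of $\mathcal C$ which dies by time $t$. By $(*)$, a path in the enlarged segment from time $0$ to time $t+u$ is at $y$ at time $s$, and avoids $\mathcal C$ afterwards.

Exploring $\mathcal C$ reveals only marks based in its closure. So such a path exists with conditional probability at most $1/(3L)$. If $K$ has no site, the same bound is immediate. Finally, $(1-1/(3L))^L\ge1/2$.

(v) We may assume that both segments contain sites. Let $x$ be the site of $I$ closest to $J$. Let $F_I$ be the event that no path in $I$ covers the time interval $[0,1]$, starts at time $-t$ or at site $x$, and ends at time $t$ or at site $x$.

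In $(*)$, choose the most likely unit interval for $s$ and translate it to $[0,1]$. This shows that $F_I$ has probability at least $d_I(t)/t$. Define $F_J$ in the same way.

Suppose that $F_I$ and $F_J$ occur, and that the bond joining the two sets of sites has no arrow during $[0,1]$. Then no path stays in $I\cup J$ during $[-t,t]$. These three events are independent. ∎

### 3.2. Decimation

The next lemma is a one-sided form of the decimation of [11, 15]. Let $(F,G)$ be either $(M,B)$ or $(B,M)$, and let $\mu\ge0$. We say that a segment $I$ has *cost $g$ at level $\mu$* if:

- in the case $G=B$, we have $B(I)\le g$;
- in the case $G=M$, we have $d_I(u)\ge ue^{-g}$ for some $u\in[1,e^\mu]$.

This property persists when $\mu$ increases, and it implies $G(I)\le g+1$. We also have the following rule.

$(**)$ *Suppose that $I$ and $J$ have costs $g,g'\ge\mu$ at level $\mu$, and that $F(I\cap J)\ge\mu$. Suppose that $I\cap J$ contains a site if $F=M$, and a bond if $F=B$. Then $I\cup J$ has cost $g+g'-\mu+C\varepsilon$ at level $\mu$.*

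If $G=B$, apply Lemma 3.1(iii) at an $e^\mu$-active site of $I\cap J$.

If $G=M$, put $u=e^\mu$. A path in $I\cup J$ stays in $I$, stays in $J$, or traverses $I\cap J$ in one of the two directions. By Harris' inequality and (2.1),
$$d_{I\cup J}(u)\ge e^{-2}d_I(u)d_J(u)\ge cu^2e^{-g-g'}.$$
This proves $(**)$.

Let $N_0,\dots,N_n$ be disjoint segments listed from left to right, called *nodes*. Each contains a site if $F=M$, and a bond if $F=B$. The *link* $K_i$ is the smallest segment containing $N_{i-1}$ and $N_i$. Let $K$ be the union of the links.

**Lemma 3.2.** *Suppose that $F(N_i)\ge a_i$ and that $K_i$ has cost $g_i$ at level $\mu$. Suppose also that $g_1,\dots,g_n$ and $a_1,\dots,a_{n-1}$ are at least $\mu$. Then*
$$F(K)\ge a_0-g_1+a_1-\dots-g_n+a_n-Cn\varepsilon,$$
$$G(K)\le\max_{i\le j}\,(g_i-a_i+g_{i+1}-\dots-a_{j-1}+g_j)+Cn\varepsilon.$$

**Proof.** For $n=1$, use Lemma 3.1(ii). For $n\ge2$, raise $\mu$ to the minimum of $g_1,\dots,g_n,a_1,\dots,a_{n-1}$.

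If the minimum is $a_i$, delete the node $N_i$. By $(**)$, the new link $K_i\cup K_{i+1}$ has cost $g_i-a_i+g_{i+1}+C\varepsilon$, which is at least $\mu$.

If the minimum is $g_i$, replace $N_{i-1}$ and $N_i$ by the single node $K_i$. By Lemma 3.1(ii),
$$F(K_i)\ge a_{i-1}-g_i+a_i-C\varepsilon.$$
If the new node is not an end node, replace this value by its maximum with $\mu$. Monotonicity allows this, and the value remains within $C\varepsilon$ of $a_{i-1}-g_i+a_i$. By $(**)$, the costs of the adjacent links increase by at most $C\varepsilon$.

In both cases we obtain a chain with one node fewer, which satisfies the hypotheses. The total alternating sum changes by at most $C\varepsilon$, and the maximum increases by at most $C\varepsilon$. Induction completes the proof. ∎

Applied to single sites and bonds, Lemma 3.2 has an error of order $L\varepsilon$. To do better, we construct large nodes directly and use their true values of $M$ and $B$.

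### 3.3. Construction of a potential

**Proposition 3.1.** *Let $1\le\ell\le L$. Suppose that $\min\{M(I),B(I)\}\le\Gamma_0$ for every interval $I\subset\Lambda$ with at most $\ell$ sites. Then $\Lambda$ has an $E$-potential with*
$$E=C(\Gamma_0+H+\varepsilon^2L/\ell).$$

**Proof.** Put $\Delta=C_2\varepsilon^2$, where $C_2$ is a large universal constant.

*Step 1: cores and barriers.* Let $\Gamma\ge\Gamma_0+3\Delta$, and consider the $e^\Gamma$-active sites. Join two consecutive ones $y<y'$ if $B([y,y'])\le\Gamma-\Delta$. The intervals spanned by the resulting classes are called *cores*. The segments forming the rest of $\Lambda$ are called *barriers*.

Barriers contain no active site. A barrier $D$ lying between two cores satisfies $B(D)>\Gamma-\Delta$.

Bisect a core $A$ repeatedly at its median active site, and apply Lemma 3.1(iii). There are at most $1+\log_2L$ generations. Each adds at most $C\varepsilon$ to the bound on $B$, as long as that bound is below $\Gamma$. Hence
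$$B(A)\le\Gamma.\tag{3.1}$$

If a segment $I$ meets only one barrier $D$, then (3.1) and Lemma 3.1(iii) give
$$B(I)\le\max\{B(I\cap D),\Gamma\}+C\varepsilon.\tag{3.2}$$

If $I$ meets at most one core $A$, then parts (i) and (iv) of Lemma 3.1 give
$$d_I\bigl((2k+L)e^\Gamma\bigr)\ge\tfrac18\min\{1,e^\Gamma/\tau(I\cap A)\}.$$
Thus, for $G=M$,
$$I\text{ has cost }\max\{M(I\cap A),\Gamma\}+C\varepsilon\text{ at level }\Gamma+\log(2k+L).\tag{3.3}$$
In particular, $M\le\Gamma+C\varepsilon$ on barriers.

Let $I,J$ be disjoint and adjacent. We claim that
$$\begin{aligned}|M(I\cup J)-M(I)-M(J)|&\le C\Gamma&&\text{if both lie in one core,}\\ |B(I\cup J)-B(I)-B(J)|&\le C\Gamma&&\text{if both lie in one barrier.}\end{aligned}\tag{3.4}$$
The lower bounds follow from Lemma 3.1(ii), (3.1) and (3.3). The upper bound for $B$ is in Lemma 3.1(iii). The upper bound for $M$ follows from parts (v) and (i), with $t=\lceil2ke^\Gamma\rceil$.

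The second line of (3.4) remains valid when new bonds are attached to a piece of a barrier, since these do not change $M$.

*Step 2: the number of cores.* Let $A$ be a core other than the first and the last, and let $D,D'$ be the adjacent barriers. Suppose that $A$ contains a $u$-active site, where $u\ge e^\Gamma$. Put
$$t=\frac{\min\{u,T(D),T(D')\}}{24L}.$$
By (2.1), the probability that $D$ or $D'$ is traversed outwards by time $t$ is at most $1/(6L)$. So, with probability at least $1/(6L)$, a path stays in $D\cup A\cup D'$ during $[0,t]$. By (2.1) again,
$$M(D\cup A\cup D')\ge\min\{\log u,B(D),B(D')\}-C\varepsilon.\tag{3.5}$$

Take $u=e^\Gamma$. Then both $M$ and $B$ exceed $\Gamma_0$ on the smallest interval containing $D\cup A\cup D'$. That interval therefore has more than $\ell$ sites. Each site belongs to at most three such intervals, so the number of cores satisfies $n(\Gamma)\le CL/\ell$.

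*Step 3: the choice of $\Gamma$.* Let $\Gamma^+=\Gamma+3\Delta$. A site which is active for $\Gamma^+$ is active for $\Gamma$. By (3.1), two such sites in the same $\Gamma$-core belong to the same $\Gamma^+$-core. Hence $n(\Gamma^+)\le n(\Gamma)$.

By Step 2, we can therefore choose
$$\Gamma\le\Gamma_0+C\Delta L/\ell\qquad\text{with}\qquad n(\Gamma^+)=n(\Gamma).$$
Each $\Gamma$-core then contains exactly one $\Gamma^+$-core. From now on, cores and barriers refer to this $\Gamma$.

If a barrier $D$ lies between cores $A$ and $A'$, then $B(A\cup D\cup A')>\Gamma+2\Delta$. By (3.2), $B(D)\ge\Gamma+2\Delta-C\varepsilon$. Now use (3.5) with $u=e^{\Gamma^+}$, and then (3.3). We obtain
$$B(D)\ge\Gamma+\Delta,\qquad M(A)\ge\Gamma+\Delta\tag{3.6}$$
for every barrier between two cores, and every core other than the first and the last.

*Step 4: the potential.* Define $S$ at the separations between consecutive elements, from left to right. Across an initial piece $I$ of a core, it increases by $M(I)$. Across an initial piece $I$ of a barrier, it decreases by $B(I)$.

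Then $S$ is monotone on each core and each barrier. By (3.4), its increment across any piece $I$ of one of them is $M(I)$ or $-B(I)$, respectively, up to $C\Gamma$.

Let $J\subset\Lambda$ be an interval, with extension $\hat J$. A new bond of rate $1$ changes $B$ by at most $C\varepsilon$, so we may assume that there is a new bond at each end. Counting the new bonds as parts of barriers, write
$$\hat J=D_0\cup A_1\cup D_1\cup\dots\cup A_n\cup D_n,$$
where the $A_i$ are the nonempty intersections of $J$ with the cores. If $n=0$, then (2.2) follows from (3.3) and (3.4).

Let $n\ge1$, and put $m_i=M(A_i)$ and $b_i=B(D_i)$. Up to an error $C\Gamma$,
$$\operatorname{rise}_S(J)=\max_{i\le j}(m_i-b_i+\dots+m_j),\qquad \operatorname{drop}_S(\hat J)=\max_{i\le j}(b_i-m_{i+1}+\dots+b_j).\tag{3.7}$$
We apply Lemma 3.2 to two chains.

First take $(F,G)=(M,B)$, at level $0$. The nodes are the $A_i$, with values $m_i$, together with the outer endpoints of the two new bonds, with values $0$. By (3.2) and (3.6), the link containing $D_i$ has cost $b_i+C\varepsilon$ for $0<i<n$. By (3.1) and Lemma 3.1(iii), the two end links have costs $b_i+C\Gamma$.

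The whole chain bounds $B(\hat J)$ from above by the second maximum in (3.7). Its subchains bound $M(J)$ from below by the first. In both cases the error is at most $C(\Gamma+n\varepsilon)$.

Next take $(F,G)=(B,M)$, at level $\Gamma+\log(2k+L)$. The nodes are the $D_i$, with values $b_i$. By (3.6), the interior values exceed the level. By (3.3) and (3.6), the link containing $A_i$ has cost $m_i+C\varepsilon$ for $1<i<n$, and cost $m_i+C\Gamma$ for $i=1,n$. These costs also exceed the level. Lemma 3.2 now gives the two opposite bounds, with the same error.

Finally, assign to each site the value of $S$ immediately to its left. This changes rises and drops by at most $C(H+\Gamma)$. Since $n\le CL/\ell$, the proposition follows. ∎

### 3.4. Proof of Lemma 2.1

For integers $a<b$, let $\hat J$ be the interval $[a,b-1]$ with a bond of rate $e^{-w}$ attached at each end, where $w=C_1H(b-a)$. Put
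$$X(a,b)=2w-B(\hat J).$$
This variable depends only on the pairs $(\delta_x,\lambda_x)$ with $a\le x<b$, and $|X(a,b)|\le CH(b-a)$.

Let $S$ be an $E$-potential for an interval containing $[a,b]$. Its rise on $[a,b-1]$ is at most $w+E$. So, up to $CE$, its largest drop on $\hat J$ is the one from end to end. Hence
$$X(a,b)=S(b)-S(a)+O(E+H).\tag{3.8}$$
In particular, within that interval, the *defect* $X(a,c)-X(a,b)-X(b,c)$ is $O(E+H)$.

Let $\psi\in(0,1)$. Say that *$\psi$ is admissible* if each interval with $L$ sites has an $E$-potential with $\|E\|_q\le C_qHL^\psi$ for all $q$.

Suppose that $\psi$ is admissible. Summing expected defects shows that $\gamma=\lim_j2^{-j}EX(0,2^j)$ exists, and that
$$|EX(0,2^j)-\gamma2^j|\le CH2^{j\psi}.$$
Let $\ell\le L$ be a power of $2$. Let $Z_1,Z_2,\dots$ be the centred values of $X$ on the successive blocks of length $\ell$. They are i.i.d. We claim that, for $0<x\le L$,
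$$\Bigl\|X(0,x)-\gamma x-\sum_{j\le x/\ell}Z_j\Bigr\|_q\le C_qH\Bigl(\ell+\sqrt L\sum_{\ell\le2^i\le L}2^{i(\psi-1/2)}\Bigr).\tag{3.9}$$

If $x$ is a power of $2$, bisect $[0,x]$ down to length $\ell$. The defects of the blocks of length $2^i$ are independent. By the Marcinkiewicz–Zygmund inequality, their centred sum has norm at most $C_qH(x/2^i)^{1/2}2^{i\psi}$. For general $x$, use its binary expansion and sum the resulting geometric series. This proves (3.9).

*A first admissible exponent.* In Proposition 3.1 we can always take $\Gamma_0=CH\ell$. The choice $\ell=\lceil\sqrt L\rceil$ gives $E\le CH\sqrt L\log^2(2L)$. So $0.6$ is admissible, with a deterministic bound. By (3.9) with $\ell=1$,
$$\|X(0,x)-\gamma x\|_q\le C_qHx^{0.6}.$$

*An exponent below $1/2$.* A linear function has either no rise or no drop. So, by (3.8), an interval $I$ with at most $\ell$ sites satisfies
$$\min\{M(I),B(I)\}\le CH\ell^{0.6}+\max_{a<b\text{ in }I}|X(a,b)-\gamma(b-a)|.$$
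In Proposition 3.1 we can thus take $\Gamma_0$ with $\|\Gamma_0\|_q\le C_qHL^{2/q}\ell^{0.6}$. Choose $\ell=\lceil L^{0.6}\rceil$ and $q$ large. This shows that $0.45$ is admissible. The right side of (3.9) is therefore at most
$$C_qH(\ell+\sqrt L\,\ell^{-0.05}).\tag{3.10}$$

*The constants.* For $\ell$ a power of $2$, let $\sigma_\ell^2=\operatorname{Var}X(0,\ell)/\ell$. The bound on the defect gives $|\sigma_{2\ell}-\sigma_\ell|\le CH\ell^{-0.05}$. Hence $\sigma_\ell$ has a limit $\sigma$, and
$$|\sigma-\sigma_\ell|+|\gamma-EX(0,\ell)/\ell|\le CH\ell^{-0.05}.\tag{3.11}$$
Since $X(0,\ell)$ is a continuous function of the rates, $\gamma$ and $\sigma$ are continuous in $Q$.

A single site has $M=-\log\delta_x$ and $d(1)\ge\delta_x/e$. A single bond has $B=-\log\lambda_x$. Apply Lemma 3.2 at level $0$, once with the sites as nodes and once with the bonds. This gives
$$\Bigl|X(0,\ell)-\sum_{0\le x<\ell}\log(\lambda_x/\delta_x)\Bigr|\le C\bigl(H+\ell\log(2H\ell)\bigr).\tag{3.12}$$
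Taking $\ell\in[H,2H)$ in (3.11) and (3.12) proves (1.1).

*Part (b).* Let $Y$ be a function of the rates at $\ell$ sites, and let $\rho\in[1/4,3/4]$. Differentiating the product measure and using the Cauchy–Schwarz inequality gives
$$\Bigl|\frac d{d\rho}EY\Bigr|\le C\sqrt\ell\,\|Y\|_2.$$
The difference $\gamma-EX(0,\ell)/\ell$ is the sum, over $2^i>\ell$, of $2^{-i}$ times the expected defect at length $2^i$. The differentiated series thus converges uniformly and is $O(H\ell^{-0.05})$.

For $\ell\in[H,2H)$, the same inequality and (3.12) show that $EX(0,\ell)/\ell$ has derivative $2\kappa+O(\sqrt H\log(2H))$. This proves (b).

*Part (a).* Let $L$ be a power of $2$, and let $\ell$ be the largest power of $2$ not exceeding $L^{0.1}$. By Skorokhod's embedding, $Z_1+\dots+Z_j=\tilde W(s_j)$ for a Brownian motion $\tilde W$. The increments of $s_j$ are i.i.d., with mean $\sigma_\ell^2\ell$ and $q$-norm at most $C_qH^2\ell^2$. By (3.11),
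$$\|s_{\lfloor x/\ell\rfloor}-\sigma^2x\|_q\le C_qH^2L^{0.995}\qquad(x\le L).$$
Combine this with the Brownian modulus of continuity and (3.10). Taking $q$ large to handle the maximum over $x$, we obtain
$$\Bigl\|\max_{0<x\le L}\bigl|X(0,x)-\gamma x-\tilde W(\sigma^2x)\bigr|\Bigr\|_q\le C_qHL^{0.499}.$$

Perform this coupling independently on each of the intervals $[2^j,2^{j+1}]$ and $[-2^{j+1},-2^j]$, $j\ge0$. Concatenate the Brownian pieces, with an independent piece on $[-1,1]$, to obtain $\sigma W$.

Let $S$ be a potential for $[-L,L]$ with error of order $HL^{0.45}$. By (3.8), the $q$-norm of $\max_{[-L,L]}|S-S(0)-V|$ is at most $C_qHL^{0.499}$. Hence $V$ is a potential with the required error. ∎

### 3.5. Proofs of Lemmas 2.2 and 2.3

**Proof of Lemma 2.2.** Index the excursions of $\sigma W$ below its running maximum by the value of that maximum. They form a Poisson process in which depths greater than $g$ have intensity $1/g$. The variable $U_g$ is the index of the first excursion with depth at least $g$.

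Hence $U_g$ is exponential with mean $g$. As $g$ increases, it jumps at rate $dg/g$, by independent exponential amounts with mean $g$. The process $U'$ is an independent copy of $U$.

It follows that $Y_s=e^{-s}(U_{e^s}+U'_{e^s})$ is a stationary Markov process with marginal density $ye^{-y}$. It follows $\dot y=-y$ between jumps, and jumps upwards at rate $2$ by standard exponential amounts.

Kill $Y$ when it goes below $1$. The forward operator on $[1,\infty)$ is then
$$\mathcal A\phi(y)=(y\phi)'(y)-2\phi(y)+2\int_1^y\phi(x)e^{-(y-x)}\,dx.$$
For $\phi(y)=(y-\beta)e^{-y}$, we find
$$\mathcal A\phi(y)=(-\beta y+3\beta-1)e^{-y}=-\beta\phi(y),$$
because $\beta^2=3\beta-1$.

So the normalised $\phi$ is a quasi-stationary density, from which the survival probability up to time $s$ is $e^{-\beta s}$. On $[1,\infty)$, the ratio of $\phi(y)$ to $ye^{-y}$ is bounded above and below. This proves the lemma for $z=1$.

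For other $z$, consider $Y/z$. On $[0,s]$ it is built from the same jump times as $Y$, and from $2+N$ exponential variables with rate $z$ instead of $1$. Here $N$ is Poisson with mean $2s$.

For any fixed real $r$ and for $z$ near $1$, the likelihood ratio of the two constructions has $r$th moment $m^2e^{2s(m-1)}$, where $m=m(r,z)\to1$ as $z\to1$. Hölder's inequality, used in both directions with $|r|$ large, completes the proof. ∎

**Proof of Lemma 2.3.** (a) Let $L$ be the number of sites of the interval on which $S$ is a potential. Attach to the left of $p$ a bond of rate $e^{-w}$, with $w=C_1HL$. Let $T_1$ and $T_2$ be the values of $T$ for the resulting extensions of $[p,z]$ and $[p,q]$. By (2.2),
$$\log T_1=w+S(p)-\min_{[p,z]}S+O(E),\qquad \log T_2=w+S(p)-\min_{[p,q]}S+O(E).$$

Let $\pi$ be the probability that $(z,0)$ is joined to $q$ within $[p,q]$ by time $T_1$. Apply the Markov property when the first extension is first traversed. The second extension is then traversed by time $2T_1$ with probability at least $\pi/2$. By (2.1), $\pi\le8T_1/T_2$.

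We have $T_1\ge e^w$ and $\tau([p,q])\le e^{w/2}$. So the infection lasts beyond time $T_1$ in $[p,q]$ with probability at most $Ce^{-w/2}$. This is also within the claimed bound, because the drop of $S$ is at most $w/2+E$. The second statement follows by reflection.

(b) Put $t_{-1}=0$ and $t_j=t_{j-1}+e^{m_j}T(I_{j+1})$. Then
$$t_j\le(j+1)e^{m_j}T(I_{j+1})\le(j+1)e^{-m_j}\tau(I_j).$$
By (2.1), outside an event of the stated probability, the following hold for each $j<n$. A path stays in $I_j$ during $[0,t_j]$, and $I_{j+1}$ is traversed in both directions during $[t_{j-1},t_j]$.

The relay property joins each of these paths to the next. If $n=\infty$, this produces an infinite path from $I_0$. If $n<\infty$, it joins $I_0\times\{0\}$ to every path in $I_n$ which starts at time $0$ and lasts until time $t_{n-1}$. ∎

## References

[1] Andjel, E. D. (1992). Survival of multidimensional contact process in random environments. *Bol. Soc. Brasil. Mat.* **23** 109–119.

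[2] Andjel, E. D. (2014). Convergence in distribution for subcritical 2D oriented percolation seen from its rightmost point. *Ann. Probab.* **42** 1285–1296.

[3] Andjel, E., Ezanno, F., Groisman, P. and Rolla, L. T. (2015). Subcritical contact process seen from the edge: convergence to quasi-equilibrium. *Electron. J. Probab.* **20** no. 32.

[4] Bramson, M., Durrett, R. and Schonmann, R. H. (1991). The contact process in a random environment. *Ann. Probab.* **19** 960–983.

[5] Cheliotis, D. (2005). Diffusion in random environment and the renewal theorem. *Ann. Probab.* **33** 1760–1781.

[6] Cox, J. T., Durrett, R. and Schinazi, R. (1991). The critical contact process seen from the right edge. *Probab. Theory Related Fields* **87** 325–332.

[7] Duminil-Copin, H., Tassion, V. and Teixeira, A. (2018). The box-crossing property for critical two-dimensional oriented percolation. *Probab. Theory Related Fields* **171** 685–708.

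[8] Durrett, R. (1984). Oriented percolation in two dimensions. *Ann. Probab.* **12** 999–1040.

[9] Fisher, D. S. (1995). Critical behavior of random transverse-field Ising spin chains. *Phys. Rev. B* **51** 6411–6461.

[10] Galves, A. and Presutti, E. (1987). Edge fluctuations for the one dimensional supercritical contact process. *Ann. Probab.* **15** 1131–1145.

[11] Hooyberghs, J., Iglói, F. and Vanderzande, C. (2003). Strong disorder fixed point in absorbing-state phase transitions. *Phys. Rev. Lett.* **90** 100601.

[12] Kesten, H. (1986). The limit distribution of Sinai's random walk in random environment. *Phys. A* **138** 299–309.

[13] Klein, A. (1994). Extinction of contact and percolation processes in a random environment. *Ann. Probab.* **22** 1227–1251.

[14] Liggett, T. M. (1992). The survival of one-dimensional contact processes in random environments. *Ann. Probab.* **20** 696–723.

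[15] Ma, S.-K., Dasgupta, C. and Hu, C.-K. (1979). Random antiferromagnetic chain. *Phys. Rev. Lett.* **43** 1434–1437.

[16] Neveu, J. and Pitman, J. (1989). Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion. In *Séminaire de Probabilités XXIII*. *Lecture Notes in Math.* **1372** 239–247. Springer, Berlin.

[17] Newman, C. M. and Volchan, S. B. (1996). Persistent survival of one-dimensional contact processes in random environments. *Ann. Probab.* **24** 411–421.

[18] Sinai, Ya. G. (1982). The limiting behavior of a one-dimensional random walk in a random medium. *Theory Probab. Appl.* **27** 256–268.

[19] Vojta, T. and Dickison, M. (2005). Critical behavior and Griffiths effects in the disordered contact process. *Phys. Rev. E* **72** 036126.
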